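\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dv}{div}
\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbb R}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[The defect relation on Carnot groups]{On the Defect Relation for Quasimeromorphic Mappings on Arbitrary Carnot Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the defect relation of Ahlfors and Rickman for quasimeromorphic mappings on an arbitrary Carnot group of homogeneous dimension $Q$. The sum of the defects is at most a constant multiple of $(K_OK_I)^{1-1/Q}$, even when multiplicities are truncated at a suitable finite level. No topological hypothesis is imposed on the mapping: we show that Reshetnyak's theorem on openness and discreteness holds on every Carnot group.
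\end{abstract}

\maketitle

\section*{Introduction}

Value distribution theory compares the number of solutions of $f(x)=a$ in a large ball with the average of this number over $a$. By Picard's theorem, a nonconstant meromorphic function in the plane omits at most two values. The defect relations of Nevanlinna and Ahlfors~\cite{Ah} say much more: outside a small set of radii, the relative deficits of finitely many values add up to at most $2+o(1)$, even if multiple roots are counted once.

In $\R^n$ the role of analytic functions is played by mappings with bounded distortion, or quasiregular mappings. Reshetnyak~\cite{Re} proved that they are open and discrete. Rickman obtained for them a Picard theorem~\cite{R1} and a defect relation~\cite{R2,R4,R5}, with constants depending on $n$ and on the distortion. For $n\ge3$ these constants must tend to infinity with the distortion~\cite{R3,DP}. Potential-theoretic proofs of the Picard theorem were found by Eremenko and Lewis~\cite{EL} and by Bonk and Poggi-Corradini~\cite{BP}. The latter method has recently been extended to quasiregular values~\cite{KO,KZ}.

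On Carnot groups the theory was developed by Heinonen and Holopainen~\cite{HH}, Dairbekov~\cite{Da} and Vodopyanov~\cite{V2}. The closest predecessor of this paper is the work of Markina and Vodopyanov~\cite{MV}, who proved the defect relation on $\mathbb H$-type groups. They lift the radial curves of polar coordinates, which are available only on special groups~\cite{BT}. Their argument gives a constant that is exponential in $(K_OK_I)^{1/(Q-1)}$, where $K_O$ and $K_I$ are the outer and inner dilatations. On a general group there is also a more basic obstacle. The earlier proofs of openness and discreteness use a locally Lipschitz singular solution of the $Q$-Laplace equation. Kleiner, M\"uller and Xie~\cite{KMX} extended the analytic part of the theory to all Carnot groups, and they point out that the existence of such a solution is an open problem.

In the present paper we remove both restrictions, make the constant polynomial, and truncate the multiplicities. Several ideas come from earlier work. The push-forward of a test function is a classical tool~\cite[Chapter~II]{R4}. Lightness is obtained from a divergence identity and doubly logarithmic test functions, as in~\cite{VM,OZ}. Potentials with disjoint supports are used in~\cite{EL}. The Euclidean case of the crowding estimate in Lemma~\ref{crowd} is essentially~\cite[Lemma~5.3]{BP} and goes back to Rickman, as does the plan of examining the values separately on each piece of a Whitney decomposition. The main new step is Proposition~\ref{local}, in which one test function for each value replaces the lifting of curves.

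Section~1 contains the definitions and the results that we quote. In Section~2 we prove openness and discreteness. Section~3 treats averages of the counting function, and Section~4 gives a local defect relation. Section~5 contains the passage from local to global estimates. The two defect theorems are proved in Sections~6 and~7.

We now state the results. Let $n_m(r,a)$ be the number of $a$-points of $f$ in the ball $B_r$, where a point of local index $i$ is counted $\min(i,m)$ times. Let $\nu(r,1)$ be the average over the unit sphere of the full counting function $n(r,\cdot)$; see Section~3. Quasimeromorphic mappings are understood in the purely analytic sense of Definition~\ref{def}.

\begin{theorem}\label{main}
Let $\G$ be a Carnot group of homogeneous dimension $Q\ge2$, and let $f:\G\to\overline\G$ be a nonconstant quasimeromorphic mapping with dilatations $K_O,K_I$. There is a set $E\subset[1,\infty)$ with $\int_E dr/r<\infty$ such that
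\begin{equation}\label{defect}
\limsup_{r\to\infty,\ r\notin E}\ \sum_{j=1}^q\Big(1-\frac{n_m(r,a_j)}{\nu(r,1)}\Big)_+\le C(\G)\,(K_OK_I)^{1-1/Q}
\end{equation}
for all distinct $a_1,\dots,a_q\in\overline\G$. The integer $m$ depends only on $\G$, $K_I$ and $a_1,\dots,a_q$.
\end{theorem}

Since $n_m\le n$, this contains the main theorem of~\cite{MV}. As far as we know, the bound and the truncation are new also in $\R^n$, $n\ge3$. There $K_I\le K_O^{n-1}$, so the right-hand side is at most $C(n)K_O^{n-1}$. In these dimensions one cannot take $m=1$, since every point on the axis of the two-to-one winding map would then contribute $1/2$.

The exponent $1-1/Q$ is optimal in the local inequality from which \eqref{defect} is derived (Example~\ref{sharp}). We do not prove that it is optimal in \eqref{defect} itself. In the plane it is not, and for $Q\ge3$ we leave this question open.

An omitted value contributes $1$ to the sum, so we obtain a Picard theorem.

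\begin{corollary}
A nonconstant quasimeromorphic mapping $f:\G\to\overline\G$ omits at most $C(\G)(K_OK_I)^{1-1/Q}$ values.
\end{corollary}

The counting functions are well defined because of the next result.

\begin{theorem}\label{resh}
Let $\Omega$ be a domain in a Carnot group $\G$ with $Q\ge2$. Every nonconstant quasimeromorphic mapping $f:\Omega\to\overline\G$ is sense-preserving, open and discrete. In particular, this holds for nonconstant mappings with bounded distortion.
\end{theorem}

The theorem of~\cite{MV} for the unit ball improves in the same way.

\begin{theorem}\label{ball}
Let $f:B_1\to\overline\G$ be a nonconstant quasimeromorphic mapping with $\limsup_{r\to1}(1-r)^{Q-1}\nu(r,1)=\infty$. There is a set $E\subset(0,1)$ with
\[
\liminf_{r\to1}\frac{\mes_1(E\cap[r,1))}{1-r}=0
\]
such that \eqref{defect} holds with $r\to1$ in place of $r\to\infty$.
\end{theorem}

\section{Notations and definitions}

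Throughout, $\G$ is a Carnot group with dilations $\delta_s$ and homogeneous dimension $Q\ge2$, and $Q'=Q/(Q-1)$. We write $d$ for the Carnot--Carath\'eodory distance, $B(x,r)$ for its open balls, and $\nabla_0$ for the horizontal gradient. The Haar measure is normalized by $\mes B(x,r)=r^Q$. The one-point compactification $\overline\G$ is a topological sphere.

We fix a homogeneous norm $|\cdot|$ that is Lipschitz with respect to $d$, and put $B_r=\{|x|<r\}$. One may take $d(0,\cdot)$, or any homogeneous norm that is smooth off the origin. The letters $C,c$ denote positive constants depending only on $\G$ and this norm. They may change from line to line.

For a horizontal Sobolev mapping $f$, let $D_Hf$ be the horizontal differential, $|D_Hf|$ and $\ell$ its largest and smallest singular values, and $J$ the determinant of the Pansu differential.

\begin{definition}\label{def}
A continuous mapping $f:\Omega\to\overline\G$ of a domain $\Omega\subset\G$ is \emph{quasimeromorphic} with dilatations $K_O,K_I\ge1$ if on the open set $\Omega'=f^{-1}(\G)$ it belongs to $W^{1,Q}_{\loc}$ and satisfies
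\begin{equation}\label{dist}
|D_Hf|^Q\le K_OJ,\qquad J\le K_I\ell^Q\qquad\text{a.e.}
\end{equation}
\end{definition}

The first inequality implies the second for some $K_I$; see~\cite[Section~1]{MV}. Unlike~\cite{MV}, we assume neither openness and discreteness nor a bound on the multiplicity. At almost every point either $J>0$ or $D_Hf=0$. Expressions containing the factor $J$ or $D_Hf$ are taken to be zero where $J=0$. From now on $f$ is nonconstant and quasimeromorphic, and
\[
\Lambda=(K_OK_I)^{1-1/Q}.
\]

We use the following known results.

\smallskip
(F1) \emph{Poincar\'e inequality}~\cite{Je}. If $B=B(x,r)$ and $g_B$ is the mean of $g$ over $B$, then $\int_B|g-g_B|^Q\le Cr^Q\int_B|\nabla_0g|^Q$.

\smallskip
(F2) \emph{Capacity estimate}~\cite{He,HK}. There is $L=L(\G)\ge1$ with the following property. If a continuous $w\in W^{1,Q}(B(x,Lr))$ equals $0$ and $1$ on two continua in $\overline B(x,r)$ of diameter at least $\varepsilon r$, then $\int_{B(x,Lr)}|\nabla_0w|^Q\ge c(\varepsilon)>0$.

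\smallskip
(F3) \emph{Change of variables}~\cite{KMX,V1}. In $\Omega'$ the mapping $f$ is Pansu differentiable a.e.\ and maps null sets to null sets. For Borel $\varphi\ge0$,
\[
\int_{\Omega'}\varphi J\,dx=\int_\G\sum_{f(x)=y}\varphi(x)\,dy.
\]

(F4) \emph{Divergence identity}. If $V$ is a smooth horizontal vector field with compact support and $\eta\in C_0^\infty(\Omega')$, then
\[
\int\eta\,(\dv V)(f)\,J\,dx=-\int\big\langle J(D_Hf)^{-1}V(f),\nabla_0\eta\big\rangle\,dx.
\]
Indeed, let $\omega$ be the contraction of the volume form with $V$. The Approximation Theorem of~\cite{KMX} gives smooth mappings $f_\rho$ such that $f_\rho^*\omega$ and $f_\rho^*d\omega$ converge in $L^1_{\loc}$ to the Pansu pullbacks of $\omega$ and $d\omega$. The identity is the limit of Stokes' formula for $f_\rho$.

\smallskip
(F5) \emph{Singular solution}~\cite{BHT}. There is a continuous $u\in W^{1,Q}_{\loc}(\G\setminus\{0\})$ such that $\dv(|\nabla_0u|^{Q-2}\nabla_0u)=0$ weakly in $\G\setminus\{0\}$ and $u(\delta_sy)=u(y)-\log s$.

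\smallskip
We fix such a function $u$ and need no further regularity of it. On $\mathbb H$-type groups we take the norm used in~\cite{MV} and $u=-\log|\cdot|$, which is $Q$-harmonic by~\cite{HH}.

\section{Properties of quasimeromorphic mappings}

By (F3), almost every $y\in\G$ has the property that $f$ is Pansu differentiable with $J>0$ at all points of $f^{-1}(y)$.

\begin{lemma}\label{push}
Let $\eta$ be a Lipschitz function with compact support in $\Omega$, and put $f_*\eta(y)=\sum_{f(x)=y}\eta(x)$. Then $f_*\eta\in W^{1,1}_{\loc}(\G)$ and
\begin{equation}\label{grad}
\nabla_0f_*\eta(y)=\sum_{f(x)=y}\big(D_Hf(x)^{-1}\big)^T\nabla_0\eta(x)\qquad\text{a.e.}
\end{equation}
If $\eta\ge0$, then $g=(f_*(\eta^Q))^{1/Q}$ belongs to $W^{1,Q}_{\loc}(\G)$ and
\begin{equation}\label{KI}
\|\nabla_0g\|_Q^Q\le K_I\|\nabla_0\eta\|_Q^Q.
\end{equation}
\end{lemma}

\begin{proof}
For compact $Y\subset\G$ the set $f^{-1}(Y)\cap\supp\eta$ is compact in $\Omega'$. Since $J/\ell\le K_I^{1/Q}J^{1/Q'}$, (F3) shows that both sums are integrable over $Y$. Taking $Y=\supp V$, we also see that (F4) applies to $\eta$ after cutting off and mollifying. Changing variables on both sides of (F4) gives \eqref{grad}.

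Put $h(y)^Q=\sum_{f(x)=y}|\nabla_0\eta(x)|^Q\ell(x)^{-Q}$. By (F3) and \eqref{dist}, $\|h\|_Q^Q\le K_I\|\nabla_0\eta\|_Q^Q$. Formula \eqref{grad} for $\eta^Q$ and H\"older's inequality give $|\nabla_0(g^Q)|\le Qg^{Q-1}h$. Hence $|\nabla_0(\varepsilon+g^Q)^{1/Q}|\le h$, and we let $\varepsilon\to0$.
\end{proof}

\begin{lemma}\label{light}
For every $a\in\overline\G$ the set $f^{-1}(a)$ is totally disconnected.
\end{lemma}

\begin{proof}
After a left translation of the target we may assume that $a=0$ or $a=\infty$. Put $\tau(y)=-\log d(0,y)$ in the first case and $\tau(y)=\log d(0,y)$ in the second. Let $\eta\ge0$ and $g$ be as in Lemma~\ref{push}. Set $A_i=\{i\le\tau\le i+1\}$ and $g_i=(\mes A_i)^{-1/Q}\|g\|_{L^Q(A_i)}$.

The set $\G\setminus\{0\}$ is connected, so $A_0\cup A_1$ is covered by a finite chain of balls whose closures miss $0$. Applying (F1) along this chain and dilating, we get
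\[
|g_{i+1}-g_i|\le C\|\nabla_0g\|_{L^Q(\{|\tau-i|\le C\})}.
\]
The sets on the right have bounded overlap. Therefore $g_i\le g_0+Ci^{1/Q'}\|\nabla_0g\|_Q$, that is, $g_i^Q=O(i^{Q-1})$.

For an integer $k\ge2$ let $\psi_k$ equal $0$ on $\{\tau\le1\}$, $\log\tau/\log k$ on $\{1<\tau<k\}$, and $1$ on $\{\tau\ge k\}$. By \eqref{dist} and (F3),
\begin{equation}\label{loglog}
\int\eta^Q|\nabla_0(\psi_k\circ f)|^Q\le K_O\int g^Q|\nabla_0\psi_k|^Q\le\frac{CK_O}{(\log k)^Q}\sum_{i=1}^{k-1}\frac{g_i^Q}{i^Q}\longrightarrow0
\end{equation}
as $k\to\infty$.

Suppose that $f^{-1}(a)$ contains a nondegenerate continuum. If $f^{-1}(a)$ has empty interior, take $x$ on this continuum. Otherwise take $x\in\Omega$ on the boundary of the interior of $f^{-1}(a)$, which is possible because $f$ is nonconstant. In both cases a small ball $B(x,r)$ with $\overline B(x,Lr)\subset\Omega$ contains nondegenerate continua $F_1\subset f^{-1}(a)$ and $F_0\subset\Omega\setminus f^{-1}(a)$. For large $k$ the function $(2\psi_k\circ f-1)_+$ equals $1$ on $F_1$ and $0$ on $F_0$. If we choose $\eta=1$ on $B(x,Lr)$, then \eqref{loglog} contradicts (F2).
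\end{proof}

\begin{proof}[Proof of Theorem~\ref{resh}]
We use the classical degree argument; compare~\cite{TY}. Let $D\Subset\Omega$ be open. A point of Pansu differentiability with $J>0$ is isolated in its fibre and has local degree one, since the blow-ups of $f$ converge to an automorphism with positive determinant. Hence $\deg(f,D,y)=\card(D\cap f^{-1}(y))$ for almost all $y\notin f(\partial D)$.

Let $y\in f(D)\setminus f(\partial D)$, and let $Y$ be a connected open neighborhood of $y$ that misses $f(\partial D)$. By Lemma~\ref{light}, $f$ is not constant on any ball. So $J>0$ on a subset of $D\cap f^{-1}(Y)$ of positive measure. The degree is constant on $Y$, and (F3) shows that it is positive. Thus $f$ is sense-preserving.

By Lemma~\ref{light}, each $x$ has arbitrarily small neighborhoods $D$ with $y=f(x)\notin f(\partial D)$. The degree is positive near $y$, so $f(D)$ is a neighborhood of $y$, and $f$ is open. If the compact totally disconnected set $D\cap f^{-1}(y)$ has at least $k$ points, it splits into $k$ nonempty compact parts with disjoint neighborhoods. Additivity of the degree gives $k\le\deg(f,D,y)$. Hence $f$ is discrete.
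\end{proof}

The local index $i(x,f)\ge1$ is now defined, and we set
\[
n(S,y)=\sum_{x\in S\cap f^{-1}(y)}i(x,f),\qquad n(r,y)=n(B_r,y).
\]
From now on $f_*\eta(y)=\sum_{f(x)=y}i(x,f)\eta(x)$, which agrees a.e.\ with the earlier definition. Since the degree is additive and locally constant, $f_*\eta$ is continuous on $\overline\G$ for every $\eta\in C_0(\Omega)$. In particular, $n(S,\cdot)$ is bounded when $S\subset\Omega$ is compact.

This bound and (F3) justify two approximations by smooth functions.
\begin{itemize}
\item[(a)] If $\eta\in C_0(\Omega)\cap W^{1,Q}(\Omega)$, then $f_*\eta\in W^{1,Q}_{\loc}(\G)$ and \eqref{grad} holds. Indeed, the $L^Q$-norm of the sum in \eqref{grad} is at most a multiple of $\|\nabla_0\eta\|_Q$ for $\eta$ supported in a fixed compact set.
\item[(b)] If $\psi\in C(\overline\G)\cap W^{1,Q}_{\loc}(\G)$ is constant near $\infty$, then $\psi\circ f\in W^{1,Q}_{\loc}(\Omega)$ and $\nabla_0(\psi\circ f)=(D_Hf)^T\nabla_0\psi(f)$. Indeed, the $L^Q$-norm of the last expression over a compact set is at most a multiple of $\|\nabla_0\psi\|_Q$.
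\end{itemize}

\section{Main inequalities for averages}

Put $u_a(y)=u(a^{-1}y)$ for $a\in\G$, and $u_\infty=-u$. Each $u_a$ extends continuously to a function $\overline\G\to[-\infty,\infty]$. The sets $\{u_a>t\}$ form a basis of neighborhoods of $a$.

Dilations identify $\G\setminus\{0\}$ with $\{u=0\}\times\R$. The measure $|\nabla_0u|^Qdy$ is dilation invariant, so it is a product measure. Hence there are a constant $\kappa=\kappa(\G)>0$ and probability measures $\sigma_{a,t}$ on the spheres $\{u_a=t\}$, weakly continuous in $t$, such that
\begin{equation}\label{coarea}
\int F|\nabla_0u_a|^Q\,dy=\kappa\int_\R\int F\,d\sigma_{a,t}\,dt.
\end{equation}
Define Radon measures on $\Omega$ by
\[
\mu_{a,t}(S)=\int n(S,y)\,d\sigma_{a,t}(y),
\]
and put $\mu=\mu_{0,0}$ and $\nu(r)=\nu(r,1)=\mu(B_r)$. On $\mathbb H$-type groups this is the average $\nu(r,1)$ of~\cite{MV}. By the continuity of $f_*\eta$,
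\begin{equation}\label{limit}
\lim_{t\to\infty}\int\eta\,d\mu_{a,t}=f_*\eta(a),\qquad\eta\in C_0(\Omega).
\end{equation}

\begin{lemma}
If $F\in C(\G)\cap W^{1,Q}_{\loc}(\G)$ and $s<t$, then
\begin{equation}\label{flux}
\kappa\Big(\int F\,d\sigma_{a,t}-\int F\,d\sigma_{a,s}\Big)=\int_{s<u_a<t}|\nabla_0u_a|^{Q-2}\langle\nabla_0u_a,\nabla_0F\rangle\,dy.
\end{equation}
\end{lemma}

\begin{proof}
Test the equation for $u_a$ with $\chi(u_a)F$, where $\chi$ is a trapezoidal function tending to the characteristic function of $(s,t)$. Apply \eqref{coarea} to the term containing $\chi'$.
\end{proof}

\begin{lemma}\label{first}
For each $a\in\overline\G$ and $t\in\R$ there is $b=b(\G,a,t)$ such that
\[
\big|\,\|\eta\|_{L^Q(\mu_{a,t})}-\|\eta\|_{L^Q(\mu)}\big|\le bK_I^{1/Q}\|\nabla_0\eta\|_Q
\]
for all Lipschitz $\eta\ge0$ with compact support in $\Omega$.
\end{lemma}

\begin{proof}
Let $g$ be as in Lemma~\ref{push}, and let $\bar g$ be its mean over $B(0,1)$. We have $\|\eta\|_{L^Q(\mu_{a,t})}=\|g\|_{L^Q(\sigma_{a,t})}$. By \eqref{KI}, it suffices to bound $\|g-\bar g\|_{L^Q(\sigma_{a,t})}$ by a multiple of $\|\nabla_0g\|_Q$, and then to do the same for $(a,t)=(0,0)$.

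Take a smooth cutoff $\chi\geq0$ equal to $1$ on $\{u_a=t\}$ and supported in $\{|u_a-t|<1\}$. Put $\varphi=\chi|g-\bar g|$ and $\Phi=\max_s\int\varphi^Qd\sigma_{a,s}$. By \eqref{flux}, H\"older's inequality and \eqref{coarea},
\[
\kappa\Phi\le Q(2\kappa\Phi)^{1/Q'}\|\nabla_0\varphi\|_Q.
\]
Thus $\Phi^{1/Q}\le C\|\nabla_0\varphi\|_Q$. Finally, (F1) on a ball containing $\supp\chi$ and $B(0,1)$ bounds $\|\nabla_0\varphi\|_Q$ by a multiple of $\|\nabla_0g\|_Q$.
\end{proof}

Now fix distinct $a_1,\dots,a_q\in\overline\G$ and numbers $t_j$, independent of $f$, such that the closed sets $\{u_{a_j}\ge t_j\}$ are pairwise disjoint. Put
\[
\mu_j=\mu_{a_j,t_j},\qquad v_j=(u_{a_j}\circ f-t_j)_+,\qquad U_j=\{v_j>0\}.
\]
The open sets $U_j$ are pairwise disjoint, and $\mu_j(U_k)=0$ for all $j,k$. By (b), the truncations $\min(v_j,T)$ are continuous and belong to $W^{1,Q}_{\loc}(\Omega)$. On $\{0<v_j<\infty\}$ define
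\[
e_j=J\,|\nabla_0u_{a_j}(f)|^Q,\qquad W_j=J\,|\nabla_0u_{a_j}(f)|^{Q-2}(D_Hf)^{-1}\nabla_0u_{a_j}(f).
\]
The chain rule and \eqref{dist} give, almost everywhere on this set,
\begin{equation}\label{point}
\langle W_j,\nabla_0v_j\rangle=e_j,\qquad|W_j|\le K_I^{1/Q}e_j^{1/Q'},\qquad|\nabla_0v_j|^Q\le K_Oe_j.
\end{equation}
Let $\eta\in C_0(\Omega)\cap W^{1,Q}(\Omega)$ and $T>0$. Apply \eqref{coarea} and \eqref{flux} to $F=f_*\eta$, and use \eqref{grad} and (F3). This yields
\begin{align}
\int_{0<v_j<T}\eta\,e_j\,dx&=\kappa\int_0^T\!\!\int\eta\,d\mu_{a_j,t_j+s}\,ds,\label{id1}\\
\int_{0<v_j<T}\langle W_j,\nabla_0\eta\rangle\,dx&=\kappa\Big(\int\eta\,d\mu_{a_j,t_j+T}-\int\eta\,d\mu_j\Big).\label{id2}
\end{align}

\begin{lemma}\label{energy}
Let $T>0$ and $w_j=\min(v_j/T,1)$. For Lipschitz $\eta\ge0$ with compact support in $\Omega$,
\[
\int\eta^Q|\nabla_0w_j|^Q\le CK_O\Big(T^{1-Q}\int\eta^Qd\mu_j+K_I\int_{U_j}|\nabla_0\eta|^Q\Big).
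\]
\end{lemma}

\begin{proof}
Let $\Phi=\max_{0\le s\le T}\int\eta^Qd\mu_{a_j,t_j+s}$. By \eqref{id1}, $\int_{0<v_j<T}\eta^Qe_j\le\kappa T\Phi$. Hence \eqref{id2}, \eqref{point} and H\"older's inequality give
\[
\Phi\le\int\eta^Qd\mu_j+CK_I^{1/Q}(T\Phi)^{1/Q'}\|\nabla_0\eta\|_{L^Q(U_j)}.
\]
By Young's inequality, $\Phi\le2\int\eta^Qd\mu_j+CK_IT^{Q-1}\int_{U_j}|\nabla_0\eta|^Q$. The left-hand side in the lemma is at most $\kappa K_OT^{1-Q}\Phi$ by \eqref{point}.
\end{proof}

\section{Relations between capacity and counting functions}

A \emph{ring} is a set $R=\{x:\alpha\le d(x,z)\le\beta\}$ with $0\le\alpha<\beta$. Closed balls are the rings with $\alpha=0$. For $k>1$ put
\[
kR=\{x:\alpha/k\le d(x,z)\le k\beta\}.
\]
Every ring admits a Lipschitz function $\eta$ with $0\le\eta\le1$, $\eta=1$ on $R$, $\supp\eta\subset2R$ and $\|\nabla_0\eta\|_Q\le C$. A \emph{shell} is a ring with $\beta=2\alpha$. A path \emph{crosses} a shell if it lies in the shell and joins its two boundary spheres.

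\begin{lemma}\label{crowd}
Let $\gamma_1,\dots,\gamma_\lambda$ cross a shell $\Sigma$. Let $w_1,\dots,w_\lambda$ be continuous $W^{1,Q}$-functions near $\Sigma$ such that $w_j=1$ on $\gamma_j$ and $w_j=0$ on $\gamma_i$ for $i\ne j$. If $\lambda$ exceeds a constant depending on $\G$, then
\[
\sum_{j=1}^\lambda\int_\Sigma|\nabla_0w_j|^Q\ge c\lambda^{Q'}.
\]
\end{lemma}

\begin{proof}
By dilation we may assume that $\Sigma=\{1\le d(x,z)\le2\}$. Let $\varepsilon=C_1\lambda^{-1/(Q-1)}$, with $C_1$ fixed below, and let $\lambda$ be so large that $L\varepsilon\le1/8$.

For $s\in[5/4,7/4]$ choose a maximal $\varepsilon/2$-separated subset of the sphere $\{d(x,z)=s\}$. The balls of radius $\varepsilon/4$ about its points are disjoint and lie in a ring of measure at most $C\varepsilon$. So the subset has at most $C\varepsilon^{1-Q}$ points, and we fix $C_1$ so that this number is at most $\lambda/2$.

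Assign to each $\gamma_j$ a point of the subset within distance $\varepsilon/2$ of $\gamma_j$. At least $\lambda/2$ indices $j$ share their point $x$ with another index $i$. Both $\gamma_j$ and $\gamma_i$ then contain continua in $\overline B(x,\varepsilon)$ of diameter at least $\varepsilon/2$. By (F2),
\[
\sum_j\int_{|d(x,z)-s|<L\varepsilon}|\nabla_0w_j|^Q\ge c\lambda.
\]
Sum this over at least $1/(4L\varepsilon)$ values of $s$ for which the domains of integration are disjoint.
\end{proof}

\begin{lemma}\label{few}
There is $C_0=C_0(\G)\ge1$ such that the following holds with $\lambda=\lceil C_0\Lambda\rceil$. Let $\Sigma$ be a shell with $2\Sigma\subset\Omega$, let $M>0$, and suppose that $\mu_j(2\Sigma)\le M$ for all $j$. Define $T$ by $K_IT^{Q-1}=\lambda M$. Then fewer than $\lambda$ of the sets $\{v_j\ge T\}$ contain a path crossing $\Sigma$.
\end{lemma}

\begin{proof}
Suppose that $\lambda$ of them do. Apply Lemma~\ref{crowd} to the corresponding functions $w_j=\min(v_j/T,1)$, and apply Lemma~\ref{energy} with the cutoff of $\Sigma$. Since the $U_j$ are disjoint,
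\[
c\lambda^{Q'}\le CK_O(\lambda MT^{1-Q}+K_I)=2CK_OK_I.
\]
But $\lambda^{Q'}\ge C_0^{Q'}K_OK_I$, which is a contradiction for large $C_0$.
\end{proof}

The next statement is a local defect relation. It has no error term, and its constant does not depend on $q$ or on the points $a_j$.

\begin{proposition}\label{local}
Let $R_1,\dots,R_p$ be rings with $8R_i\subset\Omega$. Put $S=\bigcup R_i$, $S'=\bigcup4R_i$ and $M_i=\max_j\mu_j(8R_i)$. Then
\begin{equation}\label{locineq}
\sum_{j=1}^q\big(\mu_j(S)-n(S',a_j)\big)_+\le C\Lambda\sum_{i=1}^pM_i.
\end{equation}
\end{proposition}

\begin{proof}
Rings with $M_i=0$ may be discarded. Let $\lambda$ be as in Lemma~\ref{few}, and define $T_i$ by $K_IT_i^{Q-1}=\lambda M_i$.

If $R_i$ has radii $\alpha<\beta$, consider the concentric shell with radii $2\beta,4\beta$ and, when $\alpha>0$, the one with radii $\alpha/4,\alpha/2$. For each of these shells $\Sigma$ we have $2\Sigma\subset8R_i$. Let $I_i$ be the set of $j$ for which $\{v_j\ge T_i\}$ contains a path crossing one of them. By Lemma~\ref{few}, $\card I_i\le2\lambda$.

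Choose a Lipschitz function $\phi_i:\G\to[-1,1]$ that equals $1$ on $R_i$, equals $-1$ outside the interior of $2R_i$, and satisfies $\|\nabla_0\phi_i\|_Q\le C$. For $j\notin I_i$ put
\[
h_{ij}=\min\big(1,(\phi_i+v_j/T_i)_+\big).
\]
This is a continuous function in $W^{1,Q}_{\loc}(\Omega)$, and it equals $1$ on $R_i$. On the two shells, $h_{ij}>0$ implies $v_j>T_i$. Since $j\notin I_i$, all components of $\{h_{ij}>0\}$ that meet $R_i$ lie in $4R_i$.

Let $\zeta_{ij}$ equal $h_{ij}$ on these components and $0$ elsewhere. As $h_{ij}$ vanishes on the boundary of their union, $\zeta_{ij}\in C_0(\Omega)\cap W^{1,Q}(\Omega)$. Almost everywhere on $\{0<v_j<\infty\}$, either $\nabla_0\zeta_{ij}=0$ or $\nabla_0\zeta_{ij}=\nabla_0\phi_i+\nabla_0v_j/T_i$. In the second case \eqref{point} and Young's inequality give
\[
\langle W_j,\nabla_0\zeta_{ij}\rangle\ge\frac{e_j}{T_i}-K_I^{1/Q}e_j^{1/Q'}|\nabla_0\phi_i|\ge-K_IT_i^{Q-1}|\nabla_0\phi_i|^Q.
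\]
Thus $\langle W_j,\nabla_0\zeta_{ij}\rangle\ge-\lambda M_i|\nabla_0\phi_i|^Q$ in both cases.

Now let $\zeta_j=\max\{\zeta_{ij}:j\notin I_i\}$, with $\zeta_j=0$ if there is no such $i$. At almost every point the gradient of a finite maximum is the gradient of one of the functions. Hence
\[
\langle W_j,\nabla_0\zeta_j\rangle\ge-\lambda\sum_iM_i|\nabla_0\phi_i|^Q\qquad\text{a.e.\ on }\{0<v_j<\infty\}.
\]
Insert $\zeta_j$ in \eqref{id2} and let $T\to\infty$. By \eqref{limit},
\[
\int\zeta_j\,d\mu_j-f_*\zeta_j(a_j)\le\frac\lambda\kappa\sum_iM_i\int_{U_j}|\nabla_0\phi_i|^Q.
\]
We have $0\le\zeta_j\le1$, $\supp\zeta_j\subset S'$, and $\zeta_j=1$ on every $R_i$ with $j\notin I_i$. Therefore
\[
\mu_j(S)-n(S',a_j)\le\sum_{i:\,j\in I_i}M_i+\frac\lambda\kappa\sum_iM_i\int_{U_j}|\nabla_0\phi_i|^Q.
\]
The right-hand side is nonnegative. Sum over $j$, using $\card I_i\le2\lambda$ and the disjointness of the $U_j$.
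\end{proof}

\begin{example}\label{sharp}
The exponent of $K_OK_I$ in \eqref{locineq} cannot be lowered in $\R^n$, $n\ge2$. For large $H$ let $f(x',x_n)=(Hx',x_n)$. Then $K_O=H$, $K_I=H^{n-1}$ and $\Lambda=H^{n-1}$.

Take the single ring $R=\overline B(0,1)$ and the points $a_j=(a_j',5)$ with $a_j'\in11\mathbb Z^{n-1}$ and $|a_j'|\le H/2-5$. There are at least $cH^{n-1}$ of them. Choose $t_j$ so that $\{u_{a_j}=t_j\}$ is the sphere of radius $5$ about $a_j$. The cap $\{y_n\le1/2\}$ of this sphere lies in $f(R)$, so $\mu_j(R)\ge c$. Also $n(4R,a_j)=0$ and $M_1\le1$. The left-hand side of \eqref{locineq} is thus at least $c\Lambda M_1$.
\end{example}

\section{Auxiliary statements for the proof of the main theorem}

For $0<r<r'$ we write $\Theta(r,r')=\big(r'/(r'-r)\big)^{Q-1}$.

\subsection{Construction of the exceptional set}

The following growth lemma is of the classical Borel type.

\begin{lemma}\label{borel}
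Let $\Omega=\G$, and suppose that $\nu$ is unbounded. There is a set $E\subset[1,\infty)$ with $\int_Edr/r<\infty$ such that for large $r'\notin E$ one can choose $r<r'$ with
\begin{equation}\label{good}
\frac{\nu(r)}{\nu(r')}\to1,\qquad\frac{\Theta(r,r')}{\nu(r')}\to0\qquad\text{as }r'\to\infty.
\end{equation}
\end{lemma}

\begin{proof}
For $k\ge1$ put $N_k=e^{\sqrt k}$ and $r_k=\inf\{r\ge1:\nu(r)\ge N_k\}$. Let $E=\bigcup_k[r_k,r_ke^{1/k^2}]$. For large $r'\notin E$ choose $k$ with $N_k\le\nu(r')<N_{k+1}$, and set $r=r'e^{-1/k^2}$. Then $r>r_k$, so $\nu(r)\ge N_k$. It remains to note that $N_{k+1}/N_k\to1$ and $\Theta(r,r')\le Ck^{2(Q-1)}=o(N_k)$.
\end{proof}

\subsection{Decomposition of the ball}

To truncate multiplicities we need a covering that avoids the points of high index and whose size is linear in their number. Balls alone do not suffice, so we also use long rings. Coverings by annuli are used in a similar spirit in~\cite{GNY}.

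\begin{lemma}\label{cover}
Let $0<r<r'$, let $X\subset B_{r'}$ be finite, and let $F\subset\overline B_r\setminus X$ be compact. Then $F$ is covered by rings $R_1,\dots,R_p$ such that $16R_i\subset B_{r'}\setminus X$, no point belongs to more than $C$ of the sets $16R_i$, and
\[
p\le C\big(\card X+\Theta(r,r')\big).
\]
\end{lemma}

\begin{proof}
Let $L_0$ be the Lipschitz constant of $|\cdot|$. Put
\[
\rho_0(x)=(r'-|x|)/L_0,\qquad\rho(x)=\min(\rho_0(x),\dist(x,X)).
\]
Both functions are $1$-Lipschitz, and $B(x,\rho(x))\subset B_{r'}\setminus X$. Choose a maximal set $P\subset F$ for which the balls $B(x,\rho(x)/500)$, $x\in P$, are disjoint. It is finite, and the balls $D_x=\overline B(x,\rho(x)/100)$ cover $F$. The balls $16D_x$ lie in $B_{r'}\setminus X$. They have bounded overlap, because $\rho$ is comparable to $\rho(x)$ on $16D_x$.

Put $Y_x=X\cap B(x,200\rho(x))$. We divide $P$ into three classes.

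\smallskip
\emph{Class 1: $\rho(x)\ge\rho_0(x)/200$.} The disjoint balls $B(x,\rho(x)/500)$ lie in $\overline B_{(r+r')/2}$, and the integral of $\rho_0^{-Q}$ over each of them is at least $c$. So the number of these points is at most
\[
C\int_0^{(r+r')/2}\frac{s^{Q-1}\,ds}{(r'-s)^Q}\le C\Theta(r,r').
\]
In the other two classes $\rho(x)<\rho_0(x)/200$, and hence $\rho(x)=\dist(x,X)$.

\smallskip
\emph{Class 2: $\diam Y_x>\rho(x)/200$.} Order $X$ as $z_1,z_2,\dots$ so that each $z_k$ is a point farthest from its predecessors. Let $\theta_k$ be its distance from them, with $\theta_1=\infty$. The sequence $\theta_k$ is nonincreasing. For every $t>0$, each point of $X$ is within distance $t$ of some $z_k$ with $\theta_k>t$.

Apply this with $t=\frac13\diam Y_x$ to two points realizing the diameter. We obtain points $z_k,z_l$ with $k<l$ and $t<\theta_l\le d(z_k,z_l)\le5t$. Thus $\rho(x)$ is comparable to $\theta_l$, and $d(x,z_l)\le C\theta_l$. By comparison of volumes, a given $z_l$ arises from at most $C$ points $x$. So this class has at most $C\card X$ points.

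\smallskip
\emph{Class 3: $\diam Y_x\le\rho(x)/200$.} Group these points according to the set $Y=Y_x$. For each group fix $z\in Y$, and let $\rho_1\le\rho_2$ be the extreme values of $\rho$ on the group. For $x$ in the group we have $\rho(x)\le d(x,z)\le1.005\rho(x)$. Therefore the ring
\[
R_Y=\{y:\rho_1/2\le d(y,z)\le2\rho_2\}
\]
contains all balls $D_x$ of the group. Moreover,
\[
\diam Y\le\rho_1/200,\qquad\dist(Y,X\setminus Y)\ge198\rho_2.
\]
Two sets whose diameters are smaller than their distances to the rest of $X$ are disjoint or nested. Hence there are at most $2\card X$ groups.

Let $y\in16R_Y$ and $t=d(y,z)$, so that $\rho_1/32\le t\le32\rho_2$. The distances from $y$ to the points of $Y$ lie in $[0.84t,1.16t]$, and those to $X\setminus Y$ exceed $5t$. Thus $y\notin X$ and $Y=X\cap B(y,2\dist(y,X))$. In particular $y$ determines $Y$, so the rings $16R_Y$ are pairwise disjoint. If $x$ is a point of the group with $\rho(x)=\rho_2$, then $d(y,x)\le34\rho_2<\rho_0(x)$. So $y\in B_{r'}$.

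\smallskip
The balls $D_x$ of the first two classes and the rings $R_Y$ form the required covering.
\end{proof}

\subsection{Estimates for the truncated counting function}

\begin{proposition}\label{second}
There are an integer $m$ and a constant $b$, depending only on $\G$, $K_I$ and $a_1,\dots,a_q$, such that
\begin{equation}\label{smt}
\sum_{j=1}^q\big(\nu(r)-n_m(r',a_j)\big)_+\le C\Lambda\big(\nu(r')+b\,\Theta(r,r')\big)
\end{equation}
whenever $0<r<r'$ and $\overline B_{r'}\subset\Omega$.
\end{proposition}

\begin{proof}
The constants $b_1,b_2$ below depend on the same data as $b$, and not on $m$. Write $\Theta=\Theta(r,r')$ and $s=(r+r')/2$.

Let $I$ be the set of $j$ with $n_m(r',a_j)<\nu(r)$. Let $X$ consist of the points $x\in B_{r'}$ with $i(x,f)>m$ and $f(x)=a_j$ for some $j\in I$. Each such point contributes $m$ to $n_m(r',a_j)$, so
\[
\card X\le q\nu(r)/m.
\]
The compact set $F=\overline B_s\setminus\bigcup_jU_j$ misses $X$, and $\mu_j(F)=\mu_j(\overline B_s)$. Cover $F$ by Lemma~\ref{cover}, applied with the radii $s<r'$, and use the notation of Proposition~\ref{local}. Since $S'\subset B_{r'}\setminus X$,
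\begin{equation}\label{trunc}
n(S',a_j)\le n_m(r',a_j),\qquad j\in I.
\end{equation}

Lemma~\ref{first}, applied to the cutoff of the ring $8R_i$, gives $M_i\le2^{Q-1}\mu(16R_i)+b_1$. Therefore
\begin{equation}\label{sumM}
\sum_iM_i\le C\big(\nu(r')+b_1q\nu(r)/m+b_1\Theta\big).
\end{equation}
Next let $\eta$ equal $1$ on $B_r$, vanish outside $B_s$, and be linear in $|x|$ in between. Then $\|\nabla_0\eta\|_Q^Q\le C\Theta$. By Lemma~\ref{first} and Young's inequality,
\begin{equation}\label{lower}
\mu_j(S)\ge\mu_j(\overline B_s)\ge(1-1/q)\nu(r)-b_2\Theta.
\end{equation}
By \eqref{trunc}, \eqref{lower} and Proposition~\ref{local}, the left-hand side of \eqref{smt} is at most
\[
\nu(r)+qb_2\Theta+C\Lambda\sum_iM_i.
\]
Choose $m\ge qb_1$ and use \eqref{sumM}.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Take $m$ and $b$ from Proposition~\ref{second}. Inequality \eqref{smt} remains true when $m$ increases, so we may assume that $m\ge2^{Q-1}b$.

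Suppose first that $\nu$ is unbounded. Let $E$ be the set from Lemma~\ref{borel}, which depends only on $f$. By \eqref{smt},
\begin{equation}\label{final}
\sum_{j=1}^q\Big(1-\frac{n_m(r',a_j)}{\nu(r')}\Big)_+\le q\Big(1-\frac{\nu(r)}{\nu(r')}\Big)+C\Lambda\Big(1+b\,\frac{\Theta(r,r')}{\nu(r')}\Big).
\end{equation}
Now \eqref{defect} follows from \eqref{good}.

Suppose next that $A=\lim_{r\to\infty}\nu(r)$ is finite, and take $E=\emptyset$. The logarithmic cutoffs between $B(0,k)$ and $B(0,k^2)$ have $Q$-energy tending to zero. Lemma~\ref{first} therefore gives $\mu_{a,t}(\G)=A$ for all $a$ and $t$. By \eqref{limit}, $n(\G,a)\le A$ for all $a$, and in particular $A\ge1$.

If $A\ge2^{Q-1}b$, we obtain \eqref{defect} from \eqref{final} with $r'=2r\to\infty$. Otherwise all local indices are smaller than $m$, so $n_m=n$. Apply Proposition~\ref{local} to the single ball $\overline B(0,k)$ and let $k\to\infty$. This gives
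\[
\sum_{j=1}^q\big(A-n(\G,a_j)\big)_+\le C\Lambda A,
\]
which is \eqref{defect} in this case. \qed

\section{Proof of Theorem~\ref{ball}}

Inequality \eqref{final} holds for all $0<r<r'<1$ with $\nu(r')>0$. It suffices to construct a set $E$ outside which \eqref{good} holds as $r'\to1$.

By the hypothesis, there is an increasing sequence $s_l\to1$ with
\[
(1-s_l)\,\nu(s_l)^{1/(Q-1)}\ge l^3,\qquad1-s_{l+1}\le(1-s_l)/l.
\]
For fixed $l$ and $k\ge0$ put
\[
N_k=\nu(s_l)(1+1/l)^k,\quad r_k=\inf\{r\ge s_l:\nu(r)\ge N_k\},\quad d_k=lN_k^{-1/(Q-1)}.
\]
Let $E_l=[s_l,s_{l+1})\cap\bigcup_k[r_k,r_k+d_k]$ and $E=\bigcup_lE_l$. Then
\[
\mes_1E_l\le\sum_kd_k\le Cl^2\nu(s_l)^{-1/(Q-1)}\le C(1-s_l)/l.
\]
Hence $\mes_1(E\cap[s_l,1))\le(C+1)(1-s_l)/l$, and $E$ has the stated property.

Let $r'\in[s_l,s_{l+1})\setminus E$. Choose $k$ with $N_k\le\nu(r')<N_{k+1}$, and put $r=r'-d_k$. Then $r>r_k$, so
\[
\nu(r)\ge\frac{\nu(r')}{1+1/l},\qquad\Theta(r,r')\le d_k^{1-Q}\le\frac{\nu(r')}{l^{Q-1}}.
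\]
Since $l\to\infty$ as $r'\to1$, the theorem follows from \eqref{final}. \qed

\end{document}
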